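\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}\def\HH{{\mathbb H}}\def\V{{\mathbb V}}\def\Qb{\overline{\mathbb Q}}
\def\cM{{\mathscr M}}\def\cD{{\mathscr D}}\def\cF{{\mathscr F}}\def\cR{{\mathscr R}}
\def\cS{{\mathcal S}}\def\cK{{\mathcal K}}\def\cU{{\mathcal U}}\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}\def\cQ{{\mathcal Q}}\def\cO{{\mathcal O}}\def\cC{{\mathcal C}}
\def\ind{{\mathrm{ind}}}\def\reg{{\mathrm{reg}}}\def\fin{{\mathrm{fin}}}
\def\Div{\operatorname{Div}}\def\Hom{\operatorname{Hom}}\def\Mor{\operatorname{Mor}}
\def\im{\operatorname{Im}}\def\pr{\operatorname{pr}}\def\hgt{\operatorname{ht}}
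\def\GL{{\mathrm{GL}}}\def\SL{{\mathrm{SL}}}\def\U{{\mathrm U}}\def\NS{{\mathrm{NS}}}
\def\ot{\otimes}\def\db{\bar\partial}\def\lra{\longrightarrow}

\begin{document}
\title{A formula for the leading term of Hecke $L$-functions of CM fields,
and Beilinson's conjecture on $K_1$ of Fermat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective surface over $\Q$, and let $h^2(X)_\ind$ be the
quotient of $h^2(X)$ by its N\'eron--Severi part. On the integral part of $K_1$
one has the real regulator
\[
\reg_\R:H^3_\cM(X,\Q(2))_\Z\lra H_{\cD,\ind}
=\frac{(H^2(X(\C),\R(1))/\NS_\R)^{F_\infty=1}}{F^2H^2_{\mathrm{dR}}(X/\R)}.
\]
Betti and de Rham cohomology give a $\Q$-structure $e_{\ind,\Q}$ on
$\det H_{\cD,\ind}$. Beilinson's conjecture \cite{Be} predicts that the image of
$\reg_\R$ is a $\Q$-structure of $H_{\cD,\ind}$, whose determinant with respect to
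$e_{\ind,\Q}$ is the leading coefficient of $L(h^2(X)_\ind,s)$ at $s=1$.
In this paper we construct elements with the predicted determinant, up to an
algebraic factor, for the Fermat surfaces of every prime power degree and for many
other surfaces with complex multiplication.

The main theorem concerns Hecke characters. Let $K$ be any CM field, and let
$\chi$ be a Hecke character which is trivial on the ideles of the maximal real
subfield. Suppose that its infinity type is $z/\bar z$ at $a\geq1$ places and is
trivial at the other $b$ places. Then $\chi$ occurs in $H^2$ of a product $A$ of two
CM abelian varieties. The function $L(s,\chi)$ vanishes to order $b$ at $s=0$, and
it has no critical value when $b\geq1$. Under a local condition (H), which always
holds if $a$ is even, we find integral elements $\xi_1,\dots,\xi_b$ in
$K_1(A)\ot\Qb$ such that
\[
L^{(b)}(0,\chi)\in\Qb^\times\cdot
\det\bigl(\reg(\xi_1),\dots,\reg(\xi_b)\bigr)\cdot
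\prod_\sigma\frac{\Omega_\sigma}{2\pi i},
\]
where the $\Omega_\sigma$ are the periods of the $a$ holomorphic 2-forms belonging
to $\chi$ (Theorem \ref{main}). There is no restriction on the degree of $K$ or on
$b$.

\medskip

Our starting point is the paper of Asakura \cite{As}. He computed the regulators of
indecomposable elements on certain elliptic surfaces over $\Q$ with
$\mu_l$-action, and pointed out that for $l=5,7$ they should give
$L'(h^2(X)_\ind,1)$. Both surfaces are covered by our theorem. Asakura and Otsubo
\cite{AO} proved the non-vanishing of regulators for more CM motives, without a
comparison with $L$-values. For $K_1$ of surfaces such a comparison is known for
products of modular curves \cite{Be} and for Hilbert modular surfaces (see
\cite{Ra1}), where it comes from modular units. A'Campo, Bekki and Horawa
\cite{ABH} recently treated a case of rank two, numerically in general and with
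proof for some modular curves. For Hecke characters, the non-critical values over
imaginary quadratic fields are due to Deninger \cite{De}. I know of no earlier
result for the above characters with $b\geq1$ and $[K:\Q]>4$.

The proof compares both sides with the coherent cohomology of weight one on a
compact Shimura variety $Y$ of dimension $b$. Rational equivalences between CM
points on a second, unitary, Shimura variety give chains on $A$, and we show that
the periods of $H^1(Y,\omega)$ are regulators of combinations of these chains. Next
we show that the determinant of these periods is the period of $H^b(Y,\omega)$.
The latter is a Petersson norm, hence $L(1,\chi)$.
A relation between weight one cohomology and motivic cohomology was conjectured by
Horawa \cite{Ho}. Its prototype is the expression of Petersson norms of binary
theta series by CM values (Duke--Li \cite{DL}, Viazovska \cite{Vi}). We use Liu's
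description of Albanese varieties \cite{Liu2}, the forms of Kudla--Millson
\cite{KM} with Kudla's Green functions \cite{Ku}, and the device of enlarging a
Shimura variety by a definite space (cf.\ \cite{YZZ}). Products of theta 1-forms for
different splittings of a hermitian plane also appear in \cite{OA}.

The result falls short of the full conjecture in the following ways. We work with
coefficients in $\Qb$, so the constant is only shown to be algebraic. We give no
upper bound for motivic cohomology, and we do not identify our elements with those
of \cite{As}. Without (H) we prove only the surjectivity of the regulator. One
input is taken from a recent preprint, namely Raum's theorem \cite{Raum} on special
cycles, used in Lemma \ref{points}.

\medskip

In \S\ref{reg-sect} we fix the notation on regulators and Hecke characters.
\S\ref{theta-sect} collects what we need on theta series. The first two steps of
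the proof occupy \S\ref{H1-sect} and \S\ref{ext-sect}, and the main theorem is
stated and proved in \S\ref{main-sect}. \S\ref{ex-sect} contains the applications
to surfaces. \S\ref{app-sect} is an appendix on Hecke equivariant vector bundles.

\section{Real regulator map and Hecke characters}\label{reg-sect}
We fix $\Qb\subset\C$ and write $x\sim y$ if $x\in\Qb^\times y$.

\subsection{Chains}
Let $X$ be a smooth projective variety of dimension $n$ over a number field. A
{\it chain} is a finite sum $\xi=\sum c_i[f_i,C_i]$, where $c_i\in\Qb$ and $f_i$ is a
nonzero rational function on an integral curve $C_i\subset X$. The chains with
$\Div\xi=0$ represent the elements of
\[
H_\cM(X):=H^{2n-1}_\cM(X,\Q(n))\ot\Qb.
\]
For an embedding $\sigma$ of the base field and a 2-form $\alpha$ on $\sigma X$, put
\[
\langle\xi,\alpha\rangle:=\sum c_i\int_{\sigma C_i}\log|f_i|\,\alpha .
\]
If $\Div\xi=0$ and $\alpha$ is closed of type $(1,1)$, this is the pairing of
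$\alpha$ with the real regulator. Let $H_\cM(X)_\Z$ be Scholl's integral part
\cite{Sc2}. It is stable under correspondences and can be tested after a finite
extension of the base field. If $X$ has good reduction everywhere, it is the kernel
of the boundary maps $\Div_v$ to the Chow groups of 1-cycles of the closed fibers.

\subsection{Hecke characters and their periods}\label{hecke-sect}
Let $K$ be a CM field of degree $2d$ with maximal real subfield $F$. Consider a
unitary Hecke character $\mu$ of $K$ whose restriction to $\A_F^\times$ is the
quadratic character of $K/F$, and whose infinity type is $(z/|z|)^{\pm1}$ at every
place. It defines an abelian variety $A_\mu$ over $K$ with complex multiplication
by a field $E_\mu\subset\Qb$; we use the conventions of \cite[\S4.1]{Liu2}. For
$\sigma:K\to\C$, the part of $H^1(\sigma A_\mu,\Qb)$ on which $E_\mu$ acts by the
inclusion is a line. The $\sigma$ for which it is of type $(1,0)$ form a CM type
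$\Phi_\mu$.

Fix two such characters $\mu_1,\mu_2$. Write $A_i,E_i,\Phi_i$ for their data and
$\beta_{i,\sigma}$ for generators of the lines. Put
\begin{gather*}
\chi=\mu_1\mu_2,\qquad A=A_1\times A_2,\qquad
\beta_\sigma=\beta_{1,\sigma}\wedge\beta_{2,\sigma},\\
\Psi=\Phi_1\cap\Phi_2,\qquad B=\Phi_1\setminus\Phi_2,\qquad a=|\Psi|,\qquad b=|B|.
\end{gather*}
Thus $\beta_\sigma$ has type $(2,0)$ for $\sigma\in\Psi$ and type $(1,1)$ for
$\sigma\in B$. We identify $\Phi_1$ with the set of real places of $F$. {\it We always
assume $a\geq1$}, that is, $\chi$ has infinite order. Every $\chi$ as in the
introduction arises in this way: choose $\mu_1$ with the appropriate type at the
$a$ places and put $\mu_2=\chi\mu_1^{-1}$. The condition in the main theorem is the
following.
\begin{itemize}
\item[\bf(H)] Either $a$ is even, or $\chi_v\neq1$ for some finite place $v$ of $F$
which does not split in $K$.
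\end{itemize}
The gamma factor of $\chi$ is $\Gamma_\C(s+1)^a\Gamma_\C(s)^b$, and
$L(s,\chi^{-1})=L(s,\chi)$. Hence the order of $L(s,\chi)$ at $0$ is $b$, and
\begin{equation}\label{fe}
L(1,\chi)\sim\pi^dL^{(b)}(0,\chi).
\end{equation}

Let $p(\ ,\ )$ be Shimura's period symbol for $K$ \cite[\S32]{Sh}. It is bilinear in
formal sums of embeddings, with values in $\C^\times/\Qb^\times$ which are
represented by real numbers. Conjugating either argument inverts it. For a CM type
$\Phi$ and $\varphi\in\Phi$, the period of the $\varphi$-eigenform of an abelian
variety over $\Qb$ of type $(K,\Phi)$ is $\pi p(\varphi,\Phi)$. By the reflex
relation, $\pi p(\Phi_i,\sigma)\beta_{i,\sigma}$ is a 1-form defined over $\Qb$ for
$\sigma\in\Phi_i$. For $\sigma\in\Psi$ choose $\Omega_\sigma\neq0$ such that
$\Omega_\sigma\beta_\sigma$ is a 2-form defined over $\Qb$. Then
\begin{equation}\label{Omega}
\prod_{\sigma\in\Psi}\Omega_\sigma\sim\pi^{2a}\Omega,\qquad\Omega:=p(\Psi,\Psi)^2 .
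\end{equation}

\subsection{Three invariants of a chain on $A$}
Put $\mathsf A_i=A_i(\overline K)_\Q\ot_{E_i}\Qb$. To a chain $\xi$ on $A$ we attach the
following.
\begin{itemize}
\item $\partial\xi\in\mathsf A_1\ot\mathsf A_2$ is the image of $\Div\xi$ under
$(P_1,P_2)\mapsto P_1\ot P_2$.
\item $r_\infty(\xi)=(\langle\xi,\beta_j\rangle)_{j\in B}\in\C^B$, where $\beta_j$ is
represented by an invariant form.
\item For each finite place $v$ of $K$ choose an extension to $\overline K$, and let
$A_{i,v}$ be the reductions. Among the divisorial correspondences between $A_{1,v}$
and $A_{2,v}$ with coefficients in $\Qb$, those on which $E_1$ and $E_2$ act by the
inclusions form a space of dimension $\leq1$. Let $\cL_v$ span it, and put
$r_v(\xi)=\cL_v\cdot\Div_v\xi\in\Qb$.
\end{itemize}
If $v$ has degree one and $\mu_1,\mu_2$ are unramified at $v$, then $\cL_v=0$. Indeed
a power of $\chi(v)^{\pm1}$ is $\prod_{\sigma\in\Psi}\sigma(x)/\bar\sigma(x)$, where $x$
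generates a power of $v$. This is not a unit, so the line contains no Tate class.

\begin{lem}\label{chain}
If $\partial\xi=0$ and $r_v(\xi)=0$ for all $v$, then $r_\infty(\xi)$ lies in
\[
\cR:=r_\infty(H_\cM(A)_\Z)\subset\C^B.
\]
\end{lem}
\begin{proof}
There is a $\Qb$-linear combination $e_i$ of graphs of endomorphisms which is the
projector onto the part of the Chow motive $h_1(A_i)$ where $E_i$ acts by the
inclusion (see \cite[\S\S4--5]{Sc1}). The operator $e=e_1\times e_2$ acts on chains
and preserves $r_\infty$ and $r_v$. If a 0-cycle on $A_{i,\overline K}$ maps to zero in
$\mathsf A_i$, then $e_i$ makes it rationally trivial. Over $\overline K$ one has
$Z_0(A)=Z_0(A_1)\ot Z_0(A_2)$. Hence $\partial\xi=0$ implies $e\Div\xi=\Div\zeta$, where
$\zeta$ is supported on curves of the form $C\times\{P\}$ and $\{P\}\times C$. By taking
a norm we may assume that $\zeta$ is defined over $K$. Both $r_\infty$ and $r_v$
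vanish on $\zeta$. Thus $e(e\xi-\zeta)$ is a cycle with the same $r_\infty$ and $r_v$ as
$\xi$. Its boundary at $v$ lies in $e\,\mathrm{CH}_1(A_v)_{\Qb}$. This is an eigenspace of
$\Hom(A_{1,v}^\vee,A_{2,v})\ot\Qb$, and it is dual to $\Qb\cL_v$ by the trace form. So
the boundary vanishes.
\end{proof}

\section{Theta series on unitary Shimura varieties}\label{theta-sect}
In \S\S\ref{theta-sect}--\ref{ext-sect} we assume (H) and $b\geq1$. In particular
$d\geq2$.

\subsection{Notation}\label{not-sect}
Let $W_i$ be a skew-hermitian line over $K$ whose signs are $\mu_i$-admissible in the
sense of \cite{Liu2}. Put $W=W_1\oplus W_2$ and $G=\U(W)$. Then $\mathrm{SU}(W)=D^1$ for a
quaternion algebra $D$ over $F$, which is split at $B$ and ramified at $\Psi$. By
scaling $W_2$ with a totally positive element, we can change the ramification of
$D$ at any even set of finite places which do not split in $K$. By (H) we may
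therefore assume:
\begin{equation}\label{split}
\text{$D$ is split at every finite place $v$ with $\chi_v=1$.}
\end{equation}
Let $Y$ be the tower of Shimura varieties $G(F)\backslash\HH^B\times G(\A_f)/\cK$, and
$Y^\circ$ the tower of neutral components. They are projective and defined over
$\Qb$. The decomposition of $W$ gives a CM point $y_0\in\HH^B$. The cohomology of a
tower means the direct limit over neat levels.

For a hermitian space $\V$ over the finite adeles of $K$, let $\cS(\V\ot W_i)$ be the
Weil representation on $\Qb$-valued Schwartz functions. We split it over $\U(\V)$
by $\mu_i$, and over the other member of the dual pair by $\mu_1^{\dim\V}$. Then
$\U(\V)\times G(\A_f)$ acts on
\[
\cS(\V):=\cS(\V\ot W_1)\ot\cS(\V\ot W_2).
\]
If $V$ is a totally positive space of dimension $k$, the theta series
$\theta(\phi)$ with the Gaussian at infinity are holomorphic sections of $\omega^k$
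on $Y$. Here $\omega$ is the line bundle of weight one.

All archimedean coordinates below are chosen over $\Qb$. Theta constants and their
normalized first derivatives are Siegel modular forms with algebraic Fourier
coefficients. At a point given by a product of abelian varieties of types
$(K,\Phi^{(s)})$ this has the following consequences \cite[\S\S27--32]{Sh}.
\begin{itemize}
\item[\bf(P1)] A theta constant lies in $\Qb\prod_sp(\Phi^{(s)},\Phi^{(s)})^{1/2}$. If the
Gaussian is multiplied by the coordinate belonging to $\varphi\in\Phi^{(s)}$, there
is an extra factor $p(\varphi,\Phi^{(s)})$.
\item[\bf(P2)] The cotangent vector
$\pi p(\varphi,\Phi^{(s)})p(\varphi',\Phi^{(t)})\,d\tau_{\varphi\varphi'}$ of the Siegel
modular variety is defined over $\Qb$.
\end{itemize}
Fix $\vartheta_i=p(\Phi_i,\Phi_i)^{1/2}$ and $\vartheta=\vartheta_1\vartheta_2$. We give $\omega$
the model over $\Qb$ for which theta series are $\Qb$-rational. Thus a form of weight
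$k$ is $\Qb$-rational if and only if its values at all points $(y_0,g)$ lie in
$\vartheta^k\Qb$. One has $\vartheta^2\sim\Omega\,p(B,B)^2$, and $\pi^bp(B,B)^2\bigwedge dy_j$ is
$\Qb$-rational at $y_0$ by (P2). Hence the isomorphism
\begin{equation}\label{KS}
\omega^2\cong\Omega^b_{Y^\circ},\qquad f\longmapsto\pi^b\Omega^{-1}f\bigwedge dy_j
\end{equation}
is defined over $\Qb$.

\subsection{Morphisms to $A_1$ and $A_2$}
Let $\V_1$ be the finite part of an incoherent totally positive hermitian line. For
$j\in B$ let $V_1^j$ be the line over $K$ with finite part $\V_1$ which is negative
exactly at $j$. Let $V^+$ be the standard hermitian space of dimension $k\geq3$. Put
\[
\V=\V_1\oplus V^+(\A_f),\qquad n=k+1,\qquad H=\U(\V),\qquad T=\U(\V_1).
\]
There is a tower $S=(S_\cU)_{\cU\subset H}$ of smooth projective varieties over $K$ such
that $jS$ is the Shimura variety of $V_1^j\oplus V^+$. In the same way $\V_1$ and
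$\V\oplus V^+(\A_f)$ define towers $S_1\subset S\subset\widetilde S$, with $\dim S_1=0$. The
inclusions are defined over $K$ and are the natural ones at every $j$
(\cite[Appendix C]{Liu2}, \cite[II.4]{Mi}). For $h\in H$ let $z(h)$ be the translate of
$S_1$ by $h$, regarded as a 0-cycle on $S_\cU$ and divided by its degree.

For $\phi\in\cS(\V\ot W_i)$ let $\alpha_i^j(\phi)$ be the theta 1-form on $jS$. It is
holomorphic for $i=1$ and antiholomorphic for $i=2$. At the origin of the ball its
archimedean vector is the Gaussian times $\sum_sx_s\,dz_s$, or the conjugate, where
the $x_s$ are the coordinates of $V^+\ot W_i$ at $j$. For $\phi^+\in\cS(V^+\ot W_i)$
write the theta constant as $\vartheta_i^k\theta_i^+(\phi^+)$, so that
$\theta_i^+(\phi^+)\in\Qb$.

\begin{prop}\label{alb}
After rescaling the $\beta_{i,j}$ by algebraic numbers, there are linear maps
\begin{gather*}
u_i:\cS(\V\ot W_i)\to\Mor_K(S,A_i)_\Q\ot_{E_i}\Qb,\\
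P_i:\cS(\V_1\ot W_i)\to\Mor_K(S_1,A_i)_\Q\ot_{E_i}\Qb,
\end{gather*}
and likewise $\tilde u_i$ for $\widetilde S$, equivariant for the respective unitary groups,
such that
\begin{gather}
\alpha_i^j(\phi)=\vartheta_i^n\,u_i(\phi)^*\beta_{i,j}\quad\text{for all }j\in B,\label{alb1}\\
\tilde u_i(\phi\ot\phi^+)|_S=\theta_i^+(\phi^+)u_i(\phi),\qquad
u_i(\phi_1\ot\phi^+)|_{S_1}=\theta_i^+(\phi^+)P_i(\phi_1).\label{alb2}
\end{gather}
\end{prop}
\begin{proof}
The coinvariants of $\cS(\V\ot W_i)$ under the rational center $K^1$ are a direct sum
of irreducible representations $\cS_\nu$, indexed by the characters $\nu$ of
$K^1\backslash\A^1_{K,f}$. By \cite[Theorem 1.1, Proposition 4.13, Lemma D.1]{Liu2}, each
$\cS_\nu$ occurs exactly once in $\Hom_K(\mathrm{Alb}\,S,A_i)_\Q\ot_{E_i}\Qb$, and exactly
once in $H^1(jS,\C)$. By \cite{Li}, $\alpha_i^j$ is nonzero on each $\cS_\nu$, and $\theta_i^+$
is nonzero on each of the corresponding summands for $V^+$. The kernel of
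$\Mor\to\Hom$ consists of locally constant maps, on which $H$ acts through the
determinant. At a split place the Bernstein center separates $\cS_\nu$ from such
characters, so $\cS_\nu$ lifts uniquely to $\Mor$. We obtain $u_i$ with
\[
\alpha_i^j(\phi)=c_j(\nu)\vartheta_i^n\,u_i(\phi)^*\beta_{i,j},\qquad
\phi\in\cS_\nu,\quad c_j(\nu)\in\C^\times .
\]

We show that $c_j(\nu)$ is algebraic. Write $\Phi=\Phi_i$, let $\varphi\in\Phi$ lie over the
place $j$, and put $\Phi'=\Phi-\varphi+\bar\varphi$. At the origin, $V^+\ot W_i$ has type
$\Phi$ and $V_1^j\ot W_i$ has type $\Phi'$. By (P1) and (P2), the coefficients of
$\alpha_i^j(\phi)$ in a $\Qb$-rational cotangent basis are algebraic multiples of
\[
\frac{p(\Phi',\Phi')^{1/2}\,p(\Phi,\Phi)^{k/2}\,p(\varphi,\Phi)}
{\pi\,p(\varphi,\Phi)\,p(\bar\varphi,\Phi')}\sim\frac{\vartheta_i^n}{\pi\,p(\Phi,\varphi)} .
\]
They do not vanish for all $\phi\in\cS_\nu$, because the Hecke orbit of the origin is
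dense. Since $\pi p(\Phi,\varphi)\beta_{i,\varphi}$ is defined over $\Qb$, we get
$c_j(\nu)\in\Qb$.

Do the same on $\widetilde S$, with constants $\tilde c_j(\nu)$. Normalize $u_i$ and
$\tilde u_i$ so that all constants are $1$ for one $j_0\in B$. The restriction to $jS$ of
the theta 1-form of $\phi\ot\phi^+$ is $\vartheta_i^k\theta_i^+(\phi^+)\alpha_i^j(\phi)$. For
$j=j_0$ this and the uniqueness of the lift give the first formula of \eqref{alb2}.
For any other $j$ it then gives $\tilde c_j(\nu\nu')=c_j(\nu)$ for all $\nu,\nu'$. Hence
$c_j(\nu)$ does not depend on $\nu$, and we absorb it into $\beta_{i,j}$.

Finally, the rational element which exchanges the two copies of $V^+$ fixes
$S_1\subset\widetilde S$ pointwise. Hence on $S_1$ one has
$\theta_i^+(\phi'')u_i(\phi_1\ot\phi')=\theta_i^+(\phi')u_i(\phi_1\ot\phi'')$. This defines $P_i$.
\end{proof}

\subsection{Chains on $S$ and the Kudla--Millson form}
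Let $\xi$ be a chain on $S_\cU$, and let two morphisms to $A_1$ and $A_2$ be given at a
smaller level. Pull $\xi$ back to that level, divide by the degree, and push forward
to $A$. The three invariants of the result are $E_i$-linear in each morphism (for
$r_v$ by the theorem of the cube). Composing with $u_1\ot u_2$ we obtain
\[
\partial(\xi,\phi),\qquad r_\infty(\xi,\phi),\qquad r_v(\xi,\phi),\qquad\phi\in\cS(\V).
\]
They are linear in $\phi$, and they are the invariants of a single chain on $A$.

Let $\Theta_j(\phi)$ be the Kudla--Millson theta form \cite{KM}. It is a $(1,1)$-form on
$jS$ with values in smooth sections of $\omega^n$ on $Y$. Its archimedean vector is the
product of those of $\alpha_1^j$ and $\alpha_2^j$, up to a nonzero algebraic constant
\cite[\S5]{BMM}. We normalize it by
\begin{equation}\label{prod}
\Theta_j(\phi'\ot\phi'')(y_0,1)=\alpha_1^j(\phi')\wedge\alpha_2^j(\phi'').
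\end{equation}
At the place $j$ the space $W$ is split. In the Schr\"odinger model, with
$v=\im y_j$ and $\mathbf e(x)=e^{2\pi ix}$, the vector is an algebraic multiple of
\[
\mathbf e((x,x)y_j)\;dd^c\!\int_v^\infty e^{-2\pi tR(x,z)}\frac{dt}t ,
\]
where $(x,x)+R(x,z)$ is the majorant at $z$ (\cite{Ku}, \cite{Liu1}). We normalize $dd^c$
by $dd^c\log|f|=\delta_{\Div f}$. The vectors at the other places are holomorphic on $Y$.
Differentiating in $\bar y_j$, we get
\begin{equation}\label{trans}
\db_Y\Theta_j(\phi)=dd^c\,\Xi_j(\phi),
\end{equation}
where $\Xi_j$ is an algebraic multiple of the Gaussian theta series times
$d\bar y_j/\im y_j$. At the origin the Gaussian is a product. So the average of
$\Xi_j(\phi_1\ot\phi^+)$ over $S_1$ is $\eta_j(\phi_1)\theta(\phi^+)$, where
\begin{equation}\label{eta}
\eta_j(\phi_1)=c\cdot\theta_j(\phi_1)\frac{d\bar y_j}{\im y_j},\qquad c\in\Qb^\times,
\end{equation}
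and $\theta_j$ is the Gaussian theta series of $V_1^j$ averaged over $K^1\backslash T$. It is
antiholomorphic in $y_j$ and holomorphic in the other variables. Thus $\eta_j(\phi_1)$ is
a $\db$-closed $(0,1)$-form on $Y$ with values in $\omega$.

Let $P$ be the average of $P_1\ot P_2$ over the geometric points of $S_1$. Both $\eta_j$
and $P$ factor through the coinvariants $\cS(\V_1)_T$. For $e\in\cS(\V_1)_T$ and a
$\Qb$-rational form $f$ of weight $m$, put
\[
\eta_j(e\ot f)=\eta_j(e)f,\qquad P(e\ot f)(g)=P(ge)\,f(y_0,g)/\vartheta^m .
\]
Define $\pr(\phi_1\ot\phi^+)=[\phi_1]\ot\theta(\phi^+)$. From \eqref{alb1}--\eqref{trans} we
obtain the following.

\begin{prop}\label{key}
Let $\xi$ be a chain on $S_\cU$ with $\Div\xi=\sum c_hz(h)$. Let $\phi\in\cS(\V)^\cU$, and put
$x=\sum c_h\pr(h\phi)$ and $s_j=\langle\xi,\Theta_j(\phi)\rangle$. Then, for $g\in G(\A_f)$,
\[
\db s_j=\eta_j(x),\qquad(s_j(y_0,g))_{j}=\vartheta^n\,r_\infty(\xi,g\phi),\qquad
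\partial(\xi,g\phi)=P(x)(g).
\]
\end{prop}

\subsection{An auxiliary place}
Choose a prime $p$ which splits completely in $K$ and above which $\mu_1,\mu_2$ are
unramified, and a place $w\mid p$ of $F$. Then $G_w=\GL_2(F_w)$ and $H_w=\GL_n(F_w)$. A
superscript $w$ denotes the component away from $w$. Up to unramified characters,
the Weil representations at $w$ are the spaces $\cS(M_{r\times s}(F_w))$. Let $\phi_w^0$ be
the characteristic function of the integral matrices.

\begin{lem}[Howe]\label{howe}
The $\GL_s(\cO_w)$-invariants of $\cS(M_{r\times s}(F_w))$ are spanned by the
$\GL_r(F_w)$-translates of $\phi_w^0$.
\end{lem}
\begin{proof}
An invariant function depends only on the submodule of $p^{-N}\cO_w^r/p^N\cO_w^r$ spanned
by the columns, for some $N$. The translates of $\phi^0_w$ express that this submodule
lies in a given one. Apply M\"obius inversion.
\end{proof}

\begin{lem}\label{points}
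Let $\cU=\cU^w\GL_n(\cO_w)$. The cycles $z(h)$, $h\in H_w$, span a finite dimensional subspace
of $\mathrm{CH}_0(S_\cU)\ot\Qb$.
\end{lem}
\begin{proof}
It suffices to prove this over $\C$. For $\varphi\in\cS(\V^k)^\cU$, now in the usual
Schr\"odinger model, let $Z_\varphi$ be Kudla's generating series of special 0-cycles. By
\cite[Theorem A]{Raum} it converges after applying any linear form on $\mathrm{CH}_0$. By
\cite[Theorem 3.5]{Liu1} it is then a holomorphic automorphic form on $\U(k,k)$, and
$\varphi\mapsto Z_\varphi$ is equivariant. As the space of forms of given weight and level is
finite dimensional, the coefficients of all translates of one $Z_\varphi$ span a finite
dimensional space. By Lemma \ref{howe}, so do the coefficients of all
$Z_{\varphi^w\ot\varphi_w}$ with $\varphi^w$ fixed.

Let $x_0\in\V^k$ be a basis of $V^+$. The tuples with the same Gram matrix form a closed
set isomorphic to $T\backslash H$. The corresponding coefficient is the sum over
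$h\in T\backslash H/\cU$ of $\varphi(h^{-1}x_0)$ times a positive multiple of $z(h)$. One fixed
$\varphi^w$ and a suitable $\varphi_w$ isolate any given $h\in H_w$.
\end{proof}

\begin{lem}\label{span}
Let $\cK^w=\prod\cK_v\subset G(\A_f^w)$ be open compact and let $k$ be large. There is a finite
dimensional space $\cS_0^+$ of $\cK^w$-fixed vectors away from $w$, such that $\theta$ maps
$\cS_0^+\ot\cS(V^+)_w$ onto the forms of weight $k$ fixed by $\cK^w$.
\end{lem}
\begin{proof}
We follow \cite{Li}. Since $W$ is anisotropic, the Siegel--Weil formula reads
\[
\int_{[\U(V^+)]}\theta(h\phi)(g)\,\overline{\theta(h\phi)(g')}\,dh
=c\sum_{\gamma\in G(F)}m_\phi(g'^{-1}\gamma g),\qquad c\neq0,
\]
where $m_\phi=\prod m_v$ is the matrix coefficient of $\phi$ and the Gaussian. Hence the span of
the $\theta(h\phi)$ contains the image of convolution with $m_\phi$. At infinity this
convolution projects onto the holomorphic forms of weight $k$. At the unramified places
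it acts on an irreducible representation by a nonzero ratio of $L$-factors, and their
product converges. At $w$ and at the finitely many other places, $V^+_v$ has Witt index
$\geq2$, so the Weil representation contains $C_c^\infty(G_v)$. There we can make $m_v$ a
multiple of the characteristic function of any open compact subgroup. So one $\phi^w$
serves for all levels at $w$. By the finiteness of the class number, finitely many
translates $h^w\phi^w$ suffice.
\end{proof}

\section{Regulators and the periods of $H^1(Y,\omega)$}\label{H1-sect}
Coherent cohomology is taken over $\Qb$, and we identify its complexification with
Dolbeault cohomology. This section is devoted to the following theorem.

\begin{thm}\label{H1}
For every $\phi_1\in\cS(\V_1)$, the element $([\eta_j(\phi_1)])_{j\in B}$ of
$H^1(Y^\circ,\omega)\ot_{\Qb}\C^B$ lies in $H^1(Y^\circ,\omega)\ot_{\Qb}\cR$.
\end{thm}

\subsection{Modules over the ring of modular forms}
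We may assume $\phi_1=\phi_1^w\ot\phi_{1,w}$. Choose a neat $\cK^w$ fixing $\phi_1^w$. Let
$\cK_m\subset\cK_0=\GL_2(\cO_w)$ be the principal congruence subgroups, and let $Y_m$ be the
image of $\HH^B\times G_w$ in the Shimura variety of level $\cK^w\cK_m$. Put
\[
R=\bigoplus_iR_i,\qquad R_i=\varinjlim_mH^0(Y_m,\omega^i).
\]
A finite dimensional smooth representation of $\cK_0$ defines a bundle $\mathcal E$ on $Y_0$.
Kodaira vanishing on a finite cover gives $H^q(\mathcal E\ot\omega^i)=0$ for $q>0$, $i\geq3$.
By Castelnuovo--Mumford regularity, we can fix $k$ so large that
\begin{equation}\label{gg}
\text{$\mathcal E\ot\omega^k$ is globally generated for all such $\mathcal E$,}
\end{equation}
and that Lemma \ref{span} holds. This determines $V^+$ and $S$. We take
$\cU=\cU^w\GL_n(\cO_w)$. Only finitely many vectors away from $w$ occur below, and we take
$\cU^w$ small enough to fix their tensor factors for $W_1$ and $W_2$.

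By a {\it module} we mean a graded $R$-module $M$ with a compatible smooth action of $G_w$.
It defines a quasi-coherent sheaf $\widetilde M$ on $Y_0=\operatorname{Proj}R^{\cK_0}$, whose
pull-back to the tower is $G_w$-equivariant. The functor $M\mapsto\widetilde M$ is exact. We call
$M$ {\it coherent} if $\widetilde M$ is coherent. Then $\widetilde M$ is locally free, because
Hecke orbits are dense.

Let $\cF$ be the module which in each degree consists of the functions $G_w\to\Qb$ that are
right invariant under an open subgroup. Here $f\in R_i$ acts through
$g\mapsto f(y_0,g)/\vartheta^i$. By density, $R\subset\cF$. Let $\cF^\fin$ be the union of the
coherent submodules of $\cF$.

\begin{lem}\label{coh}
Let $R\subset M\subset\cF$ be a submodule and $\rho$ a finitely generated smooth representation
of $G_w$. Let $\rho\ot R_{\geq2}\to M/R$ be a homogeneous map of modules which is surjective
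in large degrees. If the image of $(\rho\ot R_k)^{\cK_0}$ in $\cF/\cF^\fin$ is finite
dimensional, then $M$ is coherent.
\end{lem}
\begin{proof}
By \eqref{gg}, the sheaf of $M/(M\cap\cF^\fin)$ is coherent. Choose a coherent subsheaf
$\cC\subset\widetilde M$ which maps onto it, and which contains $\widetilde R$ and the images of
generators of $\rho$. The group $G_w$ is generated by $\cK_0$ and a finite symmetric set. For
$g$ in this set, $g\,\cC\subset\cC+\widetilde N$ on the tower, with a coherent submodule
$N\subset M\cap\cF^\fin$. Then $\cC+\widetilde N$ is stable under $G_w$, so it equals $\widetilde M$.
\end{proof}

\subsection{Boundary at the finite places}
\begin{lem}\label{vert}
Let $\xi$ be a chain on $S_\cU$ and $\phi=\phi^w\ot\phi_w^0$. The function
$f_v(g)=r_v(\xi,g\phi)$, placed in degree $n$, lies in $\cF^\fin$. It is zero for almost all $v$.
\end{lem}
\begin{proof}
We may assume $v\nmid p$, since otherwise $\cL_v=0$. We first show that, for fixed $v$ and
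$\phi$, the functions $f_v$ span a finite dimensional space as $\xi$ varies.

Over a finite extension of $K$, a finite cover of $S_\cU$ carries polarized abelian schemes
$\mathcal A_0,\mathcal A$ with $K$-action, such that the tower at $w$ is obtained from
$\Hom_K(T_p\mathcal A_0,T_p\mathcal A)$ \cite[\S3]{RSZ}. Some embedding of $K$ is missing from
each of their Lie algebras. Hence the fibers can have no toric degeneration, and the closure
of the image in the Siegel moduli scheme of level $p^2$ is projective over $\Z[1/p]$. By
\cite{dJ} we obtain a regular projective $\Z[1/p]$-scheme $\mathfrak S$, whose generic fiber
covers $S_\cU$, and over which the tower at $w$ is finite \'etale. We may assume that $A$
extends to an abelian scheme over $\mathfrak S$. The morphisms to $A$ extend to the \'etale
covers of $\mathfrak S$, because these are regular. Pull back $\cL_v$ and take the norm to the
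geometric fiber $\mathfrak S_v$. This attaches to $g\phi$ a numerical class
$c(g)\in N^1(\mathfrak S_v)\ot\Qb$, independent of $\xi$, with
\[
f_v(g)=c(g)\cdot\Div_v\xi'
\]
for any lift $\xi'$ of $\xi$ to $\mathfrak S$. As $N^1(\mathfrak S_v)$ has finite rank, the claim
follows. Moreover $\Div_v\xi'=0$ for almost all $v$.

Now let $\rho$ be the span of the translates of $f_v$. By \eqref{alb2} and Lemma \ref{span},
the image of $(\rho\ot R_k)^{\cK_0}$ in $\cF$ consists of functions $g\mapsto r_v(\xi,g\tilde\phi)$
computed on $\widetilde S$, where $\tilde\phi$ is $\cK_0$-invariant and lies in $\phi^w\ot\cS_0^+$
away from $w$. By Lemma \ref{howe} we may replace $\tilde\phi_w$ by the standard vector, at the
cost of replacing $\xi$ by Hecke translates. The claim, applied to $\widetilde S$, shows that
this image is finite dimensional. Apply Lemma \ref{coh} to $R+\rho R$.
\end{proof}

\subsection{Proof of Theorem \ref{H1}}
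Let $\lambda:\C^B\to\Qb$ be a $\Qb$-linear form which vanishes on $\cR$. We have to show that
$1\ot\lambda$ kills $([\eta_j(\phi_1)])_j$. By Lemma \ref{chain}, there are a linear form
$\hgt$ on $\mathsf A_1\ot\mathsf A_2$ and numbers $\lambda_v\in\Qb$ such that, on all chains of $A$,
\begin{equation}\label{height}
\lambda\circ r_\infty=\hgt\circ\,\partial+\sum_v\lambda_vr_v .
\end{equation}

Let $\rho$ be the image of $\phi_1^w\ot\cS(\V_1)_w$ in $\cS(\V_1)_T$. It is a quotient of a principal
series of $G_w$, so it is finitely generated. For $i\geq2$ let $E_{i+1}$ be the $\Qb$-space of
pairs $(s,x)$, where $x\in\rho\ot R_i$ and $s=(s_j)_{j\in B}$ are smooth sections of $\omega^{i+1}$
on some $Y_m$ with $\db s_j=\eta_j(x)$. Since $H^1(\omega^{i+1})=0$, there is an exact sequence
\begin{equation}\label{E}
0\lra R_{i+1}\ot_{\Qb}\C^B\lra E_{i+1}\lra\rho\ot R_i\lra0 .
\end{equation}
Passing to sheaves, we get an extension of $\rho\ot\cO$ by $\omega\ot\C^B$ whose connecting
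homomorphism is $\pm([\eta_j])_j$. Define a map of modules $\Delta:E\to\cF$ by
\[
\Delta(s,x)(g)=\lambda\bigl(s(y_0,g)/\vartheta^{i+1}\bigr)-\hgt(P(x)(g)).
\]
Its restriction to $R\ot\C^B$ is $1\ot\lambda$. Put $M=R+\Delta(E)$. Then $\Delta$ induces a map
$\rho\ot R_{\geq2}\to M/R$.

We claim that $M$ is coherent. By Lemmas \ref{howe} and \ref{span}, the space
$(\rho\ot R_k)^{\cK_0}$ is spanned by the $\pr(h\phi)$, where $h\in H_w$ and $\phi=\phi^w\ot\phi_w^0$
runs over a finite set. By Lemma \ref{points}, the finitely supported families $(c_h)$ such
that $\sum c_hz(h)$ is the divisor of a chain $\xi$ form a subspace of finite codimension. For such a
family, Proposition \ref{key} gives $(s,x)\in E_n$ with $x=\sum c_h\pr(h\phi)$, and by \eqref{height}
\[
\Delta(s,x)(g)=\lambda(r_\infty(\xi,g\phi))-\hgt(\partial(\xi,g\phi))=\sum_v\lambda_vr_v(\xi,g\phi).
\]
This lies in $\cF^\fin$ by Lemma \ref{vert}. The claim follows from Lemma \ref{coh}.

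Thus $M$ gives an extension of equivariant vector bundles
\[
0\lra\omega\lra\mathcal M\lra\cQ\lra0 ,
\]
and $\Delta$ maps the extension \eqref{E} to it. In particular
$(1\ot\lambda)([\eta_j(\phi_1)])_j$ lies in the image of $H^0(\cQ)\to H^1(\omega)$. The bundle $\cQ$ is a
quotient of $\rho\ot\cO$, so it is globally generated at some level. On the neutral
components, the class of the extension is an $\SL_2(F_w)$-invariant element of
$H^1(\cQ^\vee\ot\omega)$. It vanishes by Theorem \ref{bundle}. Hence the connecting homomorphism is
zero. Since pull-back to a finite cover is injective on cohomology, this finishes the proof.\qed

\section{Exterior structure on the cohomology of weight one}\label{ext-sect}
\subsection{Statement}
Let $Y_D$ be the tower $D^\times\backslash(\C\setminus\R)^B\times D^\times(\A_f)/\cK$. The tower of each
connected component is $Y^\circ$. We define $\omega$ on $Y_D$ by the automorphy factor
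$\prod_j|N\gamma|_j^{-1/2}(c_jy_j+d_j)$, where $N$ is the reduced norm, and its model over $\Qb$
by \eqref{KS}. For $I\subset B$ and $y\in\HH^B$, let $y^I$ be obtained by conjugating the
coordinates in $I$. The harmonic forms with values in $\omega$ are the sums of the forms
\[
x_I(f)=f(y^I,g)\bigwedge_{j\in I}\frac{d\bar y_j}{\im y_j},\qquad f\in H^0(Y_D,\omega)\ot\C .
\]
Let $\Pi\subset H^0(Y_D,\omega)$ be an irreducible representation of $D^\times(\A_f)$ over $\Qb$, and put
$M^q=\Hom_{D^\times(\A_f)}(\Pi,H^q(Y_D,\omega))$. By strong multiplicity one, $M^q\ot\C=\bigwedge^q\C^B$
with the basis $x_I$, $|I|=q$. The element $x_\emptyset$ lies in $M^0$.

\begin{thm}\label{ext}
Let $e_1,\dots,e_b$ be a basis of $M^1$, and write $x_j=\sum_ir_{ij}e_i$. Then
$\det(r_{ij})^{-1}x_B\in M^b$.
\end{thm}

Put $\mathcal T=\bigoplus_q\Hom(M^q,M^{q-1})$, and let $\iota_j\in\mathcal T\ot\C$ be the contraction
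which removes $x_j$. We ignore signs which depend only on $q$. It is enough to prove:
\begin{equation}\label{claim}
\text{the span of the $\iota_j$ is defined over $\Qb$.}
\end{equation}
Indeed this span maps isomorphically to $\Hom(M^1,M^0)\ot\C$, and the operators
$o_i=\sum_jr_{ij}\iota_j$ correspond to the basis dual to $(e_i)$. So they are $\Qb$-rational, while
$o_1\cdots o_b\,x_B=\pm\det(r_{ij})x_\emptyset$.

\subsection{A theta form with values in weight one}
Let $(V,Q)$ be a quadratic space over $F$ of signature $(r,2)$ at $B$, with $r$ even, and positive
at $\Psi$. Its connected Shimura varieties are projective. Let $\cL$ be the product over $B$ of the
tautological line bundles. At a place of $B$, represent a point of the domain by an isotropic vector
$z$, and put
\[
R(x,z)=\frac{2|(x,z)|^2}{|(z,\bar z)|},\qquad
\mathsf g(x)=\frac{e^{-2\pi vR(x,z)}}{(x,z)}\,\mathbf e(Q(x)\tau),\qquad v=\im\tau .
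\]
Taking $\db$ in both $\tau$ and $z$, we have an equation of currents
\begin{equation}\label{current}
\db\,\mathsf g(x)=\mathbf e(Q(x)\tau)\,\db\frac1{(x,z)}-\varphi(x),
\end{equation}
where
\[
\varphi(x)=4\pi\,\db\left(\frac{v\,(x,\bar z)}{|(z,\bar z)|}\right)
e^{-2\pi vR(x,z)}\,\mathbf e(Q(x)\tau).
\]
The form $\varphi(x)$ is smooth and $\db$-closed. Its $d\bar z$-part is Siegel's Gaussian times $v$
times linear forms on the positive subspace. Its $d\bar\tau$-part is the Gaussian times a linear
form on the negative plane. So both parts have weight $r/2$ in $\tau$. For a Schwartz function
$\phi:V(\A_f)\to\Qb$, the series
\[
\Theta(\phi)=\sum_{x\in V}\phi(x)\bigwedge_{j\in B}\varphi_j(x)\prod_{j\in\Psi}\mathbf e(Q_j(x)\tau_j)
\]
is therefore a $\db$-closed $(0,b)$-form with values in $\cL$, which transforms as a Hilbert
modular form in $\tau\in\HH^d$. Let $\Theta^q$ be its part of degree $q$ in $d\bar\tau$.

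\begin{lem}\label{orth}
{\rm(1)} The class $[\Theta^0]\in H^b(\cL)\ot\C$ is a holomorphic Hilbert modular form. Its Fourier
coefficients are $\Qb$-rational, up to a constant which does not depend on $\phi$.

{\rm(2)} If $r\geq6$, then $H^{b-1}(\cL)=0$.
\end{lem}
\begin{proof}
(1) It is holomorphic because $\db_\tau\Theta^0=-\db_z\Theta^1$. There is no constant term, as $V$ is
anisotropic and $\varphi(0)=0$. By \eqref{current}, the coefficient of index $m\gg0$ is the class of
$\sum_{Q(x)=m}\phi(x)\bigwedge_j\db(1/(x,z_j))$. This is a finite sum of Gysin images from the
subvarieties $x^\perp$, namely of the sections of $\cL\ot\det(\text{normal bundle})$ defined by $x$.
These sections come from equivariant sections over $\Qb$ on the compact dual. Hence they are
$\Qb$-rational for the canonical models of automorphic bundles \cite[III.5]{Mi}.

(2) Each K\"unneth component of a harmonic form of degree $b-1$ has degree zero in some factor, and
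is holomorphic there. If nonzero, it generates a unitary lowest weight module of
$\mathfrak{so}(r,2)$ of scalar weight one. But the weight of such a module is $0$ or at least
$(r-2)/2$ \cite{Wa}.
\end{proof}

Now take $V=(D,N)$. Then the Shimura variety is $Z=Y^\circ\times Y^\circ$ and
$\cL=\omega\boxtimes\omega$. Let $\mathsf H$ denote harmonic projection. By Serre duality,
$\mathsf H\Theta^1$ acts on $H^\bullet(Y^\circ,\omega)\ot\C$ with degree $-1$. Given $\phi$, choose a small
level $\cK$. On the component of $Y_D$ indexed by $h\in D^\times(\A_f)$, use the function
$\phi(h^{-1}xh)$. We obtain an operator on the cohomology of $Y_D$ of level $\cK$.

\begin{lem}\label{action}
On the $\Pi$-part this operator is $\sum_{j\in B}\iota_j\ot F_j$, where
\[
F_j=\sum_mc_m\,T_m\;\mathbf e\Bigl(m_j\bar\tau_j+\sum_{i\neq j}m_i\tau_i\Bigr)\frac{d\bar\tau_j}{v_j},
\qquad T_m=\int_{N(g)=m}\phi(g)\Pi(g)\,dg .
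\]
Here $m\in F$ runs over the elements which are negative exactly at $j$, and $c_m\neq0$.
\end{lem}
\begin{proof}
After unfolding, we can integrate in one variable $y'$ at a time. By equivariance we may take
$x=|m|^{1/2}\mathrm{diag}(1,\pm1)$, where $\pm$ is the sign of $m=Q(x)$. Then $(x,z)$ is a constant
times $y\mp y'$, and $R$ is a function of the hyperbolic distance from $y$ to $y'$ (resp.\ to
$-\bar y'$). Consider
\[
J=\int_\HH\mathsf g(x)\,f(\bar y')\,\frac{d\bar y'\wedge dy'}{\im y'}
\]
with $f$ holomorphic on the lower half plane. Use a disc coordinate $\zeta$ centered at $y$. If
$m>0$, the integrand is $\zeta^{-1}$ times a radial function times an antiholomorphic function, so
$J=0$. If $m<0$, put $u=-\bar y'$ and $t=|y-\bar u|^2/(4\im y\im u)$. Then $R=2|m|t$, and the mean
value property for $(\bar y-u)f(-u)$ gives
\[
J=c\,|m|^{-1/2}f(-y)\,\mathbf e(m\tau)\int_1^\infty e^{-4\pi|m|vt}\frac{dt}t,\qquad c\neq0 .
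\]
Now use \eqref{current}, noting that the input is $\db$-closed and that $J$ is holomorphic in $y$.
Up to nonzero constants, $\varphi(x)$ acts on harmonic forms as follows. For $m>0$ it is the
translation by $x$, times $\mathbf e(m\tau)$. For $m<0$ it is the contraction followed by the
translation by $x$, times $\mathbf e(m\bar\tau)d\bar\tau/v$. Take the graded tensor product over $B$.
The terms of degree one in $d\bar\tau$ are those with exactly one negative place. Finally, by strong
approximation, the sum over the $x$ of norm $m$ is a nonzero multiple of $T_m$, the same on every
component.
\end{proof}

\subsection{Proof of \eqref{claim}}
Let $V'$ be totally positive of dimension $4$. Let $Z'$ and $Z''$ be Shimura varieties of
$D\oplus V'$ and $D\oplus V'\oplus V'$. For suitable levels there are maps $i:Z\to Z'$ and
$i_1,i_2:Z'\to Z''$ with $i_1i=i_2i$. Put $\delta=i_1^*-i_2^*$.

For a closed $(0,b)$-form $\alpha$ on $Z'$ with values in $\cL$, write
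$\alpha-\mathsf H\alpha=\db\gamma$ and put
\[
\kappa(\alpha)=\mathsf H\,i^*\gamma\in H^{b-1}(Z,\cL)\ot\C .
\]
By Lemma \ref{orth} (2), this does not depend on $\gamma$. Since $i^*\delta=0$, the map $\kappa\delta$
descends to $H^b(Z'',\cL)\ot\C$. On the kernel of $\delta:H^b(Z'')\to H^b(Z')$ it is, up to sign, the
differential $d_2$ in the spectral sequence of
\[
R\Gamma(Z'',\cL)\overset{\delta}{\lra}R\Gamma(Z',\cL)\overset{i^*}{\lra}R\Gamma(Z,\cL).
\]
So it is defined over $\Qb$ on that kernel. Hence on cohomology we can write
\[
\kappa\delta=\kappa_0+\kappa_1\delta,
\]
where $\kappa_0$ is defined over $\Qb$ and $\kappa_1$ is a $\C$-linear map on $H^b(Z',\cL)\ot\C$.

At any point of $\HH^d$, and at any cusp, some theta series of $V'$ does not vanish. By noetherian
induction on the Baily--Borel compactification, there are finitely many $\Qb$-valued $\phi_s$ whose
theta series $\theta_s$ have no common zero, cusps included. Put $\Theta_s=\Theta(\phi\ot\phi_s)$ and
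$\Theta_{st}=\Theta(\phi\ot\phi_s\ot\phi_t)$. Directly from the definition,
\[
i^*\Theta_s=\theta_s\Theta,\qquad\delta\Theta_{st}=\theta_t\Theta_s-\theta_s\Theta_t .
\]
Put $g_s=\kappa(\Theta_s^0)-\kappa_1[\Theta_s^0]$. It is a smooth Hilbert modular form of moderate growth,
and
\begin{equation}\label{koszul}
\db g_s=\pm\theta_s\,\mathsf H\Theta^1,\qquad\theta_tg_s-\theta_sg_t=\kappa_0[\Theta^0_{st}].
\end{equation}

Sum over the components of $Y_D$, project to the $\Pi$-part, and apply a $\Qb$-rational linear form on
$\operatorname{End}(\Pi^\cK)$. Then the $g_s$ take values in $\mathcal T\ot\C$, and the $F_j$ become
scalar valued. Let $\cC$ be the cokernel of the map $(h_s)\mapsto(\theta_th_s-\theta_sh_t)$ on
holomorphic Hilbert modular forms of the relevant weights and level. It is defined over $\Qb$, since
these spaces have bases with algebraic Fourier coefficients. By \eqref{koszul} and Lemma
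\ref{orth} (1), the class $c\in\mathcal T\ot\cC$ of $(\theta_tg_s-\theta_sg_t)$ is $\Qb$-rational up to a
scalar.

Let $\ell$ be a linear form on $\mathcal T\ot\C$. We claim that $\ell(c)=0$ if and only if
$\ell(\iota_j)F_j=0$ for all $j$. If the latter holds, the $\ell(g_s)$ are holomorphic by Lemma
\ref{action}, so $\ell(c)=0$. Conversely let $\ell(c)=0$. Then there are holomorphic $h_s$ such that
$g=(\ell(g_s)-h_s)/\theta_s$ does not depend on $s$. It is smooth of moderate growth, and
$\db g=\pm\sum\ell(\iota_j)F_j$. The forms $F_j$ are mutually orthogonal. They are rapidly decreasing,
because $D$ is anisotropic, and they are killed by $\db^*$, as their expansions show. By Stokes' theorem
each $\ell(\iota_j)F_j$ vanishes.

It follows that the span of $\{\iota_j\mid F_j\neq0\}$ is defined over $\Qb$. For a given $j$, choose $m$
negative exactly at $j$, and $\phi$ supported near an element of norm $m$. Then $T_m\neq0$, and we can
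arrange that $F_j\neq0$. This proves \eqref{claim}, and hence Theorem \ref{ext}.\qed

\subsection{The representation attached to $\chi$}
We regard $\eta_j(\phi_1)|_{Y^\circ}$ as a form on $Y_D$, extended by zero.

\begin{prop}\label{rallis}
There is $\Pi$ with the following properties.

{\rm(1)} For some $\phi_1$ and all $j\in B$, the $\Pi$-component of $\eta_j(\phi_1)$ is $x_j(f_j)$ with
$0\neq f_j\in\Pi$.

{\rm(2)} $\nu^{-1}x_B\in M^b$, where $\nu=\Omega^{-1}\pi^{b-2d}L(1,\chi)$.
\end{prop}
\begin{proof}
Let $V_0$ be a totally positive hermitian line, and let $\theta_0(\phi)$ be its theta series on $Y$
averaged over $\U(V_0)$. Since $W$ is anisotropic, the Siegel--Weil formula \cite{Ic} gives the Rallis
inner product formula. For the probability measure on $Y$ it reads
\begin{equation}\label{norm}
\|\theta_0(\phi)\|^2=c\,\frac{L^\Sigma(1,\chi)}{\zeta_F^\Sigma(2)}\prod_{v\in\Sigma}
\int_{\U(V_0)(F_v)}(t\phi_v,\phi_v)\,dt,\qquad c\in\Qb^\times,
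\end{equation}
where $\Sigma$ is a finite set of finite places. The local integrals are algebraic. One of them
vanishes identically only if the local theta lift of the trivial character is zero. By the
conservation relation \cite{SZ}, this happens only if $W_v$ is anisotropic and $\chi_v=1$, which
\eqref{split} excludes. So $\theta_0\neq0$.

Choose $\gamma\in D^\times$ whose norm is negative exactly at $j$. It is a similitude of $W$, and it
transforms the series $\theta_j$ of \eqref{eta} into the series $\theta_0$ for $V_0=N(\gamma)V_1^j$. Hence
$\eta_j(\phi_1)=x_j(f)$ with $f$ $\Qb$-rational, and $f\neq0$ for some $\phi_1$. All these theta series
have the same unramified components at almost all places. By \cite[Theorem 4.1.2]{Ra2}, the
representations of $D^\times$ which meet them are the twists of a single $\Pi$ by characters of finite
order. These twists have the same restriction to each connected component. Therefore $f$ has a nonzero
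projection to $\Pi$. A general $\phi_1$ works for all $j$, which proves (1).

For $f\in\Pi$ put $f^*(y,g)=\overline{f(\bar y,g)}$. This form is $\Qb$-rational, because
$\bar y_0\in D^\times y_0$ and $\bar\vartheta\sim\vartheta$. By \eqref{KS}, the Serre pairing of $x_B(f)$ with a
form $f'$ is $\Omega^{-1}$ times the Petersson product of $f'$ and $f^*$ for the hyperbolic measure, up to
$\Qb^\times$. By Schur's lemma, the Petersson products of $\Qb$-rational forms in the twists of $\Pi$ all lie
in one $\Qb$-line. By \eqref{norm} this line is $\Qb\,\pi^{b-2d}L(1,\chi)$, since
$\zeta_F(2)\sim\pi^{2d}$ and the volume of $Y^\circ$ is $\sim\pi^b$. This proves (2).
\end{proof}

\section{A formula for the leading term of $L(s,\chi)$}\label{main-sect}
We can now prove our main result. The notation is that of \S\ref{hecke-sect}.

\begin{thm}\label{main}
Let $K$ be a CM field, and let $\chi=\mu_1\mu_2$ be of infinite order.

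{\rm(1)} If {\rm(H)} holds, there are $\xi_1,\dots,\xi_b\in H_\cM(A)_\Z$ such that
\[
L^{(b)}(0,\chi)\sim\det\bigl(\langle\xi_i,\beta_j\rangle\bigr)_{1\leq i\leq b,\ j\in B}\cdot
\prod_{\sigma\in\Psi}\frac{\Omega_\sigma}{2\pi i}.
\]

{\rm(2)} In every case, the regulator $r_\infty:H_\cM(A)_\Z\ot\C\to\C^B$ is surjective.
\end{thm}
\begin{proof}
(1) If $b=0$ the value is critical, and this is Shimura's theorem \cite[\S32]{Sh}. Let $b\geq1$, and take
$\Pi$ and $\phi_1$ as in Proposition \ref{rallis}. Choose a linear form $\ell:\Pi\to\Qb$ with
$\ell(f_j)\neq0$ for all $j$. Project the statement of Theorem \ref{H1} to $M^1\ot\Pi$ and apply $\ell$. For
a basis $e_i$ of $M^1$ we obtain $\xi_i\in H_\cM(A)_\Z$ such that
\[
\ell(f_j)\,x_j=\sum_i\langle\xi_i,\beta_j\rangle\,e_i\qquad\text{for all }j\in B .
\]
Theorem \ref{ext} and Proposition \ref{rallis} (2) give
\[
\det(\langle\xi_i,\beta_j\rangle)\sim\Omega^{-1}\pi^{b-2d}L(1,\chi).
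\]
By \eqref{fe} the right hand side is $\sim\pi^{-a}\Omega^{-1}L^{(b)}(0,\chi)$. Now use \eqref{Omega}.

(2) Let $F'$ be a totally real quadratic extension of $F$, and put $K'=KF'$. The characters
$\mu_i\circ N_{K'/K}$ satisfy (H), since $a$ is replaced by $2a$. Their abelian varieties are isogeny
factors of $A_i\ot K'$. By (1) the regulator over $K'$ is surjective. The norm from $K'$ to $K$ adds the
two coordinates over each $j\in B$, so the regulator over $K$ is surjective as well.
\end{proof}

\section{Example : Fermat and Delsarte surfaces}\label{ex-sect}
Let $m_0,\dots,m_3$ be monomials on $\mathbb G_m^3$ such that $(m_i/m_0)_{i=1,2,3}$ is an isogeny, and let
$\Gamma$ be its kernel. A {\it Delsarte surface} over $\Q$ is a smooth projective surface birational to
$\sum c_im_i=0$, where $c_i\in\Q^\times$. The diagonal surfaces $\sum c_ix_i^N=0$ are examples, and for
$c_i=1$ we get the Fermat surface. Put
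\[
r=\dim H_{\cD,\ind}=\operatorname{ord}_{s=1}L(h^2(X)_\ind,s).
\]

\begin{thm}\label{surf}
Let $X$ be a Delsarte surface over $\Q$.

{\rm(1)} The map $\reg_\R:H^3_\cM(X,\Q(2))_\Z\ot\R\to H_{\cD,\ind}$ is surjective. In particular there are
$r$ integral elements which are linearly independent modulo the decomposable part.

{\rm(2)} Suppose that the order of $\Gamma$ is a power of an odd prime, or that $X$ is a Fermat surface of
prime power degree. Then there are $\xi_1,\dots,\xi_r\in H^3_\cM(X,\Q(2))_\Z\ot\Qb$ such that
\[
\reg_\R(\xi_1)\wedge\dots\wedge\reg_\R(\xi_r)\sim L^{(r)}(h^2(X)_\ind,1)\cdot e_{\ind,\Q}.
\]
\end{thm}
\begin{proof}
By \cite{Shi}, the transcendental part of $H^2(X)\ot\Qb$ is a sum of lines $H_\alpha$ belonging to distinct
characters $\alpha$ of $\Gamma$. The Galois group permutes the $\alpha$ through the cyclotomic character, and
each orbit contains a line of type $(2,0)$. Fix $\alpha$, of order $N$, and put $K=\Q(\mu_N)$. The line
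$H_\alpha(1)$ defines a Hecke character $\chi$ of $K$ of infinite order. It is a Jacobi sum character,
unramified outside $N$, times a Kummer character of order dividing $N$ which depends on the $c_i$. The
orbit of $\alpha$ contributes $L(s-1,\chi)$ to $L(h^2(X)_\ind,s)$. Complex conjugation $c$ sends $H_\alpha$ to its
Poincar\'e dual, so $\chi\chi^c=1$.

Over $\Qb$ the surface is dominated by the square of a Fermat curve, and $H_\alpha$ is the tensor product of
two eigenlines in $H^1$ of the curve \cite{SK}. These lines are stable under the Galois group of $K$. Their
characters $\mu_1',\mu_2$ satisfy $\mu\mu^c=1$ for the same reason, and by their infinity type they are of
the kind considered in \S\ref{hecke-sect}. So is $\mu_1=\chi\mu_2^{-1}$, which differs from $\mu_1'$ by a
character of finite order. Hence over $\Qb$ there is a correspondence from $A$ to $X$, with coefficients in
$\Qb$, which pulls $H_\alpha$ back onto the line of $\beta$ and kills the other $H_{\alpha'}$. Both lines have the
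Galois character given by $\chi$. By averaging we may therefore assume that the correspondence is defined
over $K$.

Push the elements of Theorem \ref{main} forward to $X_K$ and take the norm to $\Q$. The results are
integral. Their pairings with the $(1,1)$-lines in the orbit of $\alpha$ are the
$\langle\xi_i,\beta_j\rangle$, and their pairings with the other orbits vanish. This proves (1).

The involution $F_\infty$ exchanges $H_\alpha$ and $H_{\alpha^{-1}}$. So the numerator of $H_{\cD,\ind}$ has one
Betti basis vector for each pair $\{\alpha,\alpha^{-1}\}$. For a pair of type $(2,0)$, $(0,2)$, a de Rham basis
vector maps to $\Omega_\sigma/2\pi i$ times the Betti one. Hence the wedge product of the Betti basis vectors of
type $(1,1)$ is $\sim\prod(\Omega_\sigma/2\pi i)\,e_{\ind,\Q}$. Thus (2) follows from Theorem \ref{main} (1) once
we check (H).

Let $\delta\in K^\times$ have trace zero. Then $\chi_\infty(\delta)=(-1)^a$, and $\chi_v(\delta)=\chi_u(-1)$ at a split
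place $v=u\bar u$. By the product formula, (H) holds whenever
\begin{equation}\label{sign}
\prod_{v=u\bar u}\chi_u(-1)=1 .
\end{equation}
Here $N$ is a power of a prime $l$, and the place above $l$ does not split in $K/F$. At the other places $\chi$
is unramified in the Fermat case, and has odd order on the units if $l$ is odd. So \eqref{sign} holds.
\end{proof}

\begin{exmp}
The Fermat surface of prime degree $l\geq5$ has $h^{1,1}=(2l^3-6l^2+7l)/3$ and Picard number
$3(l-1)(l-2)+1$. So Theorem \ref{surf} (2) gives a determinant of size
\[
r=\frac{(l-1)(l-3)(2l-7)}6 .
\]
This is $4$ for the quintic and $28$ for $l=7$.
\end{exmp}

\begin{exmp}
Let $l\geq5$ be a prime. The surface for which the regulator is computed numerically in \cite{As} is
\[
X_l:\ -12y^2=4x^3-12(9-8t^l)x+8(8t^{2l}-36t^l+27).
\]
With $x=x_1+3$ this becomes $-3y^2=x_1^3+(3x_1+4t^l)^2$. So $X_l$ is the twist by $\Q(\sqrt{-3})$ of the
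Delsarte surface $y_1^2+6x_1y_1+8t^ly_1=x_1^3$, for which $\Gamma=\mu_l$. The twist multiplies $\chi$ by a
quadratic character, and the above proof applies as long as \eqref{sign} holds. Only the places above $3$ can
contribute. They split in $K/F$ if and only if $3$ has odd order modulo $l$, and then the product is
$(-1)^{(l-1)/2}$. Hence Theorem \ref{surf} (1) holds for every $X_l$, and (2) holds for
$l\not\equiv11\pmod{12}$, with
\[
r=\frac{l-1}2-\left\lfloor\frac l3\right\rfloor .
\]
For $l=5,7$ we conclude that $L'(h^2(X_l)_\ind,1)$ is the regulator of an element of
$H^3_\cM(X_l,\Q(2))_\Z\ot\Qb$.
\end{exmp}

\section{Appendix : Hecke equivariant vector bundles}\label{app-sect}
We work over $\C$. Put $\Lambda=D^1\cap\cK^w$. By strong approximation it is dense in $\SL_2(\R)^B$ and in
$\SL_2(F_w)$. An {\it equivariant bundle} is a vector bundle on the neutral component of some $Y_m$, together
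with an action of $\Lambda$ on its pull-back to $\HH^B$ which extends that of the covering group. Its
cohomology, taken in the limit over $m$, is a smooth representation of $\SL_2(F_w)$. Equivariant coherent
sheaves are locally free by density. So equivariant bundles form an abelian category of finite length.

\begin{thm}\label{bundle}
Let $\cQ$ be an equivariant bundle which is globally generated at some level. Then
$H^1(\cQ^\vee\ot\omega)$ has no nonzero vector fixed by $\SL_2(F_w)$.
\end{thm}
\begin{proof}
Write $\omega=\bigotimes_j\omega_j$. For $t\in\Q_{>0}^B$ consider the polarization $\sum t_jc_1(\omega_j)$ with its
invariant K\"ahler metric. The Harder--Narasimhan filtration of $\cQ$, refined by the socle filtrations, is
canonical and commutes with finite \'etale covers. Hence it is equivariant. Its graded pieces are polystable,
and their slopes are $\geq0$ because $\cQ$ is globally generated.

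Let $\cP$ be such a piece. It has a Hermite--Einstein metric \cite{UY}. The Chern connection of such a metric is
unique, so it is $\Lambda$-invariant. The parallel hermitian forms defined at finite level make up a finite
dimensional smooth representation of $\SL_2(F_w)$. Such a representation is trivial, so the metric is
$\Lambda$-invariant too.

Let $\mathsf G$ be the closure of $\Lambda$ in the group of holomorphic isometries of $\cP$ which cover elements of
$\SL_2(\R)^B$. These isometries preserve the connection. So $\mathsf G$ is a Lie group, and
$\mathsf G\to\SL_2(\R)^B$ is proper, hence surjective with compact kernel. Its Lie algebra therefore contains
$\mathfrak{sl}_2(\R)^B$ as a unique ideal complementary to the kernel. Thus the universal cover of $\SL_2(\R)^B$ acts
on $\cP$, and it preserves every $\Lambda$-invariant subbundle or continuous tensor.

The rotations about a point decompose the fiber according to weights $\kappa\in\R^B$. This gives a smooth
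equivariant decomposition $\cP=\bigoplus\cP_\kappa$, in which $c_1(\cP_\kappa)$ divided by the rank is
$\sum\kappa_jc_1(\omega_j)$. The slope of $\cP_\kappa$ is a fixed positive multiple of $\sum\kappa_j/t_j$. The operator
$\db$ differs from the direct sum of the standard ones by an invariant $(0,1)$-form. Since $d\bar y_j/(\im y_j)^2$
has weight two, such a form maps $\cP_\kappa$ into the summands $\cP_{\kappa+2\epsilon_j}$, where the $\epsilon_j$ are the
unit vectors. Hence the summands of maximal slope form a holomorphic subbundle. By semistability it is all of
$\cP$. So the form vanishes, the decomposition is holomorphic, and $\sum\kappa_j/t_j\geq0$ for every weight of $\cP$.

An equivariant subbundle of $\cP_\kappa$ is homogeneous of the same weight. Hence every simple constituent of $\cQ$
has a single weight $\kappa$, which can be read off from its first Chern class. By the Jordan--H\"older theorem these
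constituents do not depend on $t$. So $\sum\kappa_j/t_j\geq0$ for all $t$, that is, $\kappa_j\geq0$ for all $j$.

Finally, $H^1(\cP_\kappa^\vee\ot\omega)$ is a space of harmonic forms. It is unitary and admissible, hence semisimple. A
fixed vector is a $\Lambda$-invariant $(0,1)$-form. This can be nonzero only if $\kappa+2\epsilon_j=(1,\dots,1)$ for some $j$,
which would force $\kappa_j=-1$. By d\'evissage, the trivial representation is not a subquotient of
$H^1(\cQ^\vee\ot\omega)$.
\end{proof}

\end{document}
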